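# Coherence Dimension and Definable Diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which diagrams of cells can be defined in homotopy type theory. To a direct category $I$ with monic arrows and finite slices we attach its *coherence dimension* $\delta(I)$, a homotopy invariant of its lattices of faces. For computable $I$, some closed type classifies the homotopy coherent $I$-diagrams in every Grothendieck $\infty$-topos if and only if $\delta(I)$ is finite, and the same holds uniformly in families. Globes have coherence dimension at most two, while simplices and cubes have infinite coherence dimension. For semi-simplicial types, $A_\infty$-spaces and $(\infty,1)$-categories we prove more: no finite list of postulates that is satisfiable in every $\infty$-topos determines their classifier, or even a type containing it.

## 1 Introduction

**Infinite coherence.** In homotopy type theory (HoTT) [UF13], globular types are defined by a short recursion on dimension. Semi-simplicial types look very similar, but Voevodsky's problem of defining them has been open since 2012; see [Alt26]. Kolomatskaia and Shulman [KS23] define them in an extension of HoTT, displayed type theory. They suggest that an unknown general principle separates the structures that HoTT can define from those it cannot. They also propose a test for any definition: in every $\infty$-topos, it should denote the classifier of the intended structures.

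In this paper we find such a principle for diagrams of cells, and prove that it is exact for this test.

**Coherence dimension.** A *shape* is a countable category in which all arrows are monic, all endomorphisms and isomorphisms are identities, and each object receives finitely many arrows. Globes, semi-simplices, semi-cubes and finite posets are examples. A *program* for a shape $I$ lists an increasing sequence of finite sieves with union $I$, and $I$ is *computable* if it has a program. We write $\mathsf{Diag}_I$ for the object of an $\infty$-topos that classifies small homotopy coherent diagrams on $I^{\mathrm{op}}$.

For set-valued presheaves $S\subseteq T$ on $I$, let $[S,T]$ be the poset of presheaves between them, and put
$$V^d(S,T)=\mathrm{sk}_d\,N[S,T].$$
An arrow $f:q\to p$ gives an inclusion of representables $y_q\subseteq y_p$. Thus $f\mapsto V^d(y_q,y_p)$ is a covariant functor on the twisted arrow category $\mathrm{Tw}(I)$, whose morphisms go from $f$ to the composites $gfh$. By a *section* of a diagram of spaces we mean a point of its homotopy limit.

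**Definition 1.1.** The *coherence dimension* $\delta(I)\le\infty$ is the least $d$ such that $V^d$ has a section over $\mathrm{Tw}(J)$ for every finite sieve $J\subseteq I$.

The full nerve $N[S,T]$ is contractible, so $\delta(I)$ measures how much of it is needed to choose points coherently. The definition is modelled on Ganea's description of Lusternik–Schnirelmann category.

**Theorem A.** *For a class $\mathcal K$ of computable shapes, the following are equivalent.*

1. *$\delta$ is bounded on $\mathcal K$ by a finite number.*
2. *There is a closed family $\mathsf T:\mathbb N\to U_1$ of HoTT such that, in every Grothendieck $\infty$-topos, $\mathsf T(e)\simeq\mathsf{Diag}_I$ whenever $e$ is a program for some $I\in\mathcal K$.*
3. *There is a closed type $\mathsf T$, of any universe level, such that in every Grothendieck $\infty$-topos each $\mathsf{Diag}_I$ with $I\in\mathcal K$ admits a monomorphism to $\mathsf T$.*

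In (3) the type $\mathsf T$ carries no further structure, and the monomorphisms need not be definable or natural.

**Postulates.** One can also try to obtain infinite coherence from axioms. Aberlé [Abe26] has recently defined semi-simplicial types using Lord's parametricity axiom, and reports further axiomatic solutions by Buchholtz. Lord's axiom refutes excluded middle, so it fails in spaces. We show that some loss of semantics is unavoidable.

A finite list of postulates is a single closed type $\mathsf{Ax}$, which need not be a proposition. Let $\mathsf T$ be a family of types over it. We say that $(\mathsf{Ax},\mathsf T)$ *captures* a class of structures if, in every Grothendieck $\infty$-topos,

- $\mathsf{Ax}$ has a global element, and
- for every such element $a$, the classifier of each structure in the class admits a monomorphism to $\mathsf T(a)$.

In Section 2.1 we define the *essential* classes of shapes by a homological condition. They include the semi-simplex category, the semi-cube category, and the class of finite truncations of either.

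**Theorem B.** *No pair $(\mathsf{Ax},\mathsf T)$ captures the diagrams on an essential class of shapes, or $A_\infty$-spaces, or $(\infty,1)$-categories.*

Thus semi-simplicial types cannot even be *specified*. If a family $\mathsf{Spec}$ on a universe were, in each $\infty$-topos, inhabited at their classifier and only there, we could take $\mathsf{Ax}=\sum_X\mathsf{Spec}(X)$. In particular the type $\lozenge\,\mathsf{SST}$ of [KS23] cannot be replaced by finitely many postulates in the language of HoTT.

Already the case $\mathsf{Ax}=\mathbf 1$ answers Voevodsky's problem negatively. It also rules out the self-interpretation asked for in [Shu14]. Each type of $n$-truncated semi-simplicial types is a closed type of $U_1$, so no closed family enumerates the closed types of $U_1$.

**Finitely coherent transformations.** When $\delta(I)\le d$, we express $I$-diagrams as a retract of diagrams on a category of height $2d+1$. The retraction involves spaces of unbounded dimension, which we enter into HoTT using the Kan–Thurston theorem [KT76].

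The converse rests on the following principle, made precise in Theorem 4.2.

**Idea 1.2.** A closed term uses only finitely many levels of coherence of the ambient $\infty$-category. A transformation between left exact functors that is natural up to a high enough finite level should therefore act, fully coherently, on every definable kind of structure.

We obtain such transformations from acyclic maps. These are epimorphisms of spaces, so factoring through one is a property. A map out of a suitable space therefore has a *support* in a lattice of faces. A chain of $k$ maps produces a chain of supports, which is a simplex of $V^k$.

**Related work.** Like displayed type theory, two-level type theory [ACKS23] obtains coherent diagrams by changing the judgments of HoTT. Our gluing construction is an $\infty$-categorical form of Shulman's [Shu15]. Filter quotients of models are studied by Rasekh [Ras25], and the use of ultraproducts to turn growing finite coherence into full coherence follows Barthel, Schlank and Stapleton [BSS20]. Acyclic types in HoTT are studied in [BJR24]. Strict interpretations in presheaves on an $\infty$-category appear in [Che22, Mar26, Pet26].

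**Outline of the paper.** Section 2 gives examples and fixes the semantics. Section 3 constructs the definitions promised by Theorem A. Section 4 proves the transfer theorem behind Idea 1.2, and Section 5 applies it to finish both theorems. Two lemmas about models are verified in Appendix A. We work in ZFC with arbitrarily large inaccessible cardinals. Limits and colimits of spaces are homotopy limits and colimits.

## 2 Shapes and Models

We first estimate $\delta$ in the basic examples. We then say what it means to interpret a type, and recall the facts we need about acyclic maps.

### 2.1 Examples of coherence dimension

**Example 2.1.** The space $V^d(S,T)$ is $(d-1)$-connected. If chains of non-identity arrows in $I$ have length at most $h$, then the nerve of $\mathrm{Tw}(I)$ has dimension at most $h$. Hence $\delta(I)\le h$.

**Example 2.2.** Let $I$ be the globe category. The subpresheaves of a globe are the globe itself, the spheres $\partial y_j$, and two hemispheres between each sphere and the next. So $[y_q,y_p]$ is a chain of diamonds and edges. The union of their nerves is a contractible subcomplex of $V^2(y_q,y_p)$, natural in $f$. Hence $\delta(I)\le2$, although the cells have spherical boundaries of all dimensions.

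A *face* of an object $p$ is a representable subpresheaf of $y_p$. Call a set $P$ of faces of $p$ *closed* if it contains the intersection of each of its nonempty subsets that has a lower bound in $P$. We order $P$ by inclusion, which gives a functor $\mathrm{Tw}(P)\to\mathrm{Tw}(I)$.

**Lemma 2.3.** *If $P$ is closed and $m>d$, then the projection*
$$H_m\big(\operatorname{colim}_{\mathrm{Tw}(P)}V^d\big)\longrightarrow H_m(\mathrm{Tw}(P))\cong H_m(P)$$
*is zero. In particular, $H_m(P)\neq0$ implies $\delta(I)\ge m$.*

*Proof.* For $q\le q'$ in $P$, let $P[q,q']$ be the interval between them in $P$. Send $S\in[y_q,y_{q'}]$ to the least member of $P$ containing it. This gives natural maps
$$V^d(y_q,y_{q'})\to\mathrm{sk}_dN P[q,q']\subseteq NP[q,q'].$$
The last space is contractible, so its colimit is $|\mathrm{Tw}(P)|$. This colimit also maps to $|P|$ by an equivalence, because each chain of $P$ lies in a least interval. Under this identification the projection factors through $\mathrm{sk}_dNP$. Finally, a section of $V^d$ would split the projection. ◁

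**Definition 2.4.** A class of shapes is *essential* if its members contain closed sets $P$ with $H_m(P)\neq0$ for arbitrarily large $m$.

The nonempty proper faces of an $n$-dimensional convex polytope form a closed set with $|P|\simeq S^{n-1}$. This proves the claims about simplices and cubes in the introduction. It also covers augmented semi-simplices and the class of posets $[1]^n$. Globes escape the argument because two hemispheres do not intersect in a face.

### 2.2 Models of homotopy type theory

By HoTT we mean Martin-Löf type theory with $\mathbf 1$, $\Sigma$, $\Pi$, identity types and a hierarchy of univalent universes $U_i$, organised by levels as in the discrete mode of [KS23]. We include $\mathbf 0$, sums, $\mathbb N$, $W$-types and pushouts, with judgmental computation on point constructors. Truncations are then definable [Rij17]. The following definition is close to that of [Pet26].

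**Definition 2.5.** A *premodel* is a finitely complete, locally cartesian closed $\infty$-category with univalent maps $\mathsf{el}_i:\widetilde U_i\to U_i$ for $i\in\mathbb N$. Pullbacks of $\mathsf{el}_i$ are called *$i$-small*, and *small* means $0$-small. We require that:

- the $i$-small maps include the equivalences and are closed under composition, diagonals and dependent products along $i$-small maps;
- the maps $\mathsf{el}_i$ and $U_i\to1$ are $(i+1)$-small.

A functor is *logical* if it preserves finite limits, dependent products and the $\mathsf{el}_i$.

Fix one of our inductive type formers and levels $i\le j$. Consider the statement that, for all parameters in $U_i$, some algebra in $U_i$ is homotopy-initial among the algebras in $U_j$. By univalence this is a proposition. It is expressed by a subterminal object built from the universes by finite limits and dependent products. A *model* is a premodel in which all these subterminal objects are terminal.

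It follows that **a premodel with a conservative logical functor to a model is a model**. Slices of models are models. So are products, filtered colimits and pullbacks of models along logical functors, since all the structure is computed componentwise and classifying squares are unique.

The contexts of HoTT, localised at the equivalences, form a model $\mathsf{Syn}$, in which pushout types give finite colimits [Kap17, AP25]. An *interpretation* in a model $\mathcal E$ is a logical functor $\mathsf{Syn}\to\mathcal E$. The next two lemmas are proved in Appendix A. For a functor $H:\mathcal A\to\mathcal D$, let $\mathrm{Gl}(H)$ be the $\infty$-category of pairs $(A,\;X\to HA)$.

**Lemma 2.6.** *Let $H:\mathcal A\to\mathcal D$ be a left exact functor between premodels that preserves $i$-small maps for all $i$. Then $\mathrm{Gl}(H)$ is a premodel whose $i$-small maps are those with $i$-small components. The projection to $\mathcal A$ is logical, and so is $\mathrm{Gl}(H)\to\mathrm{Gl}(LH)$ for any logical $L:\mathcal D\to\mathcal D'$.*

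**Lemma 2.7.** *Every model admits an interpretation.*

A Grothendieck $\infty$-topos becomes a model when we choose sufficiently large inaccessibles $\kappa_0<\kappa_1<\cdots$ and let $\mathsf{el}_i$ classify the relatively $\kappa_i$-compact maps [Lur09, §6.1.6]. Interpretations in these models are called *standard*. They include those of [Shu19]. The phrase "in every Grothendieck $\infty$-topos" in Theorems A and B means "under every standard interpretation".

A *sketch* $\mathbb S$ is a countable category with a set of finite cones, and an *algebra* is a diagram sending these to limit cones. In a Grothendieck $\infty$-topos, the functor sending $C$ to the space of small algebras over $C$ is represented by an object $\mathsf{Alg}_{\mathbb S}$. This covers $\mathsf{Diag}_I$. It also covers $A_\infty$-spaces, as Segal objects with $X_0\simeq1$, and $(\infty,1)$-categories, as complete Segal objects.

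### 2.3 Acyclic maps

A space is *acyclic* if it has the integral homology of a point, and a map is acyclic if its fibres are. Acyclic maps are closed under composition and pullback. If $X\to X'$ is acyclic, then
$$\mathrm{Map}(X',A)\to\mathrm{Map}(X,A)$$
is an inclusion of components. Its image consists of the maps killing the kernels of $\pi_1X\to\pi_1X'$ at all base points [HH79, Rap19].

In particular acyclic maps are epimorphisms, and $A\simeq\mathrm{Map}(F,A)$ when $F$ is acyclic and $A$ is simply connected. The join of two acyclic spaces is acyclic and simply connected, hence contractible.

## 3 Defining Diagrams

In this section we prove the implication (1)⇒(2) of Theorem A. Sections 3.1 and 3.2 show that certain constructions of fixed finite complexity are definable. Section 3.3 reduces $I$-diagrams to these.

We write $\mathrm{Psh}$ for presheaves of spaces, $[c]$ for a representable, and $\{w,F\}$ for the limit of $F$ weighted by $w$. Throughout, $E\subseteq\mathbb N$ is an arbitrary set of inputs on which a given algorithm succeeds.

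### 3.1 Constant diagrams

**Lemma 3.1.** *Let $\mathcal J$ be a finite category. Suppose an algorithm computes, from $e\in E$, a $\mathcal J$-diagram $X_e$ of countable simplicial sets. Then there is a $\mathcal J$-diagram of small objects in $\mathsf{Syn}/\mathbb N$ whose fibre at each $e\in E$ is sent by every standard interpretation to the diagram of constant objects $X_e$.*

*Proof.* Maunder's form of the Kan–Thurston theorem [Mau81] assigns to an ordered simplicial complex $X$ a complex $\mathrm{KT}(X)$ with aspherical components and an acyclic map $\mathrm{KT}(X)\to X$. It is natural for order-preserving nondegenerate maps. It is glued by an explicit recursion from one finite block for each simplex, so it is computable. It extends functorially to simplicial sets by forgetting degeneracies and subdividing twice.

Put $X'=\mathrm{KT}(X)$ and $X''=\mathrm{KT}(X'\times_XX')$, computing the homotopy pullback with $\mathrm{Ex}^\infty$. The pushout of $X'\leftarrow X'\times_XX'\to X'$ is $X$, since its fibres over $X$ are joins of two acyclic spaces. Precomposing a span with an epimorphism does not change its pushout. Therefore
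$$X\simeq X'\sqcup_{X''}X'$$
naturally in $X$, and the three spaces on the right are $1$-types.

The simplices of dimension at most two in $X'_e$ and $X''_e$ are decidable subsets of $\mathbb N$, with computable structure maps. Let $\Phi(e)$ be the proposition that these computations halt and satisfy the required equations. It is arithmetical and true for $e\in E$, so it holds in every Grothendieck $\infty$-topos.

Over $\sum_e\Phi(e)$ we now have a diagram of $2$-truncated semi-simplicial sets. It is automatically coherent, since sets form a $1$-category. Take realisations, which are finite colimits, then $1$-truncations, and then the displayed pushout. Standard interpretations preserve all three operations. ◁

### 3.2 Categories of bounded height

**Lemma 3.2.** *Fix $m$. Suppose an algorithm computes, from $e\in E$, a countable category $Q$ with a conservative functor to $[m]$, and a functor $\Theta$ from $Q$ to countable simplicial presheaves on $Q$. Then there is a closed family $\mathbb N\to U_1$ whose value at $e\in E$ classifies, under every standard interpretation, the small presheaves $F$ on $Q$ equipped with an equivalence $F\simeq\{\Theta(-),F\}$.*

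*Proof.* Let $Q_j$ be the groupoid of chains of $j$ non-invertible arrows of $Q$. These form a semi-simplicial groupoid that is empty above degree $m$. The Rezk nerve of $Q$ is obtained from it by freely adding degeneracies. Hence $Q$ is the coend of $Q_j\times[j]$ over the $m$-truncated semi-simplex category.

Now work in any model, and let $\mathrm{Sm}(C)$ be the $\infty$-category of small maps into $C$. For a small $m$-truncated semi-simplicial object $Q_\bullet$, put
$$\mathcal P(C)=\int_{j}\mathrm{Fun}\big([j]^{\mathrm{op}},\mathrm{Sm}(C\times Q_j)\big).$$
This is a finite limit whose shape depends only on $m$. The presheaf $\mathrm{Fun}([j]^{\mathrm{op}},\mathrm{Sm}(-))^\simeq$ is represented by the type of strings of $j$ composable functions in $U_0$. So $\mathcal P(-)^\simeq$ is represented by an object $D$, a finite limit of exponentials.

Likewise, the mapping spaces of $\mathcal P$ are represented by finite limits of $\Pi$-types. This gives a functor $\mathrm{Hom}:\mathcal P^{\mathrm{op}}\times\mathcal P\to\mathrm{Sm}$, natural in $C$. An object
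$$\Theta\in\int_j\mathrm{Fun}([j],\mathcal P(Q_j))$$
thus gives a natural endofunctor $\mathrm{Hom}(\Theta,-)$ of $\mathcal P$, and hence a map $\theta:D\to D$.

These constructions are preserved by logical functors. In a Grothendieck $\infty$-topos with $Q_\bullet$ and $\Theta$ constant, descent identifies $D$ with the classifier of small presheaves on $Q$, and $\theta$ with the weighted limit.

It remains to supply $Q_\bullet$ and $\Theta$ in $\mathsf{Syn}/\mathbb N$. Unwinding the ends, such a pair is a diagram of small objects, indexed by a finite category depending only on $m$, in which finitely many specified cones are limit cones. Its vertices are the $Q_j$, their binary products, and the pullbacks to these of the total space of $\Theta$. Lemma 3.1 provides the diagram. Restrict to the subtype of $\mathbb N$ on which the cones are limit cones, and take $\sum_{F:D}(F=\theta F)$. ◁

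### 3.3 The retraction

**Lemma 3.3.** *From a finite shape $J$ with $\delta(J)\le d$ one can compute a finite category $Q$ with a conservative functor to $[2d+1]$, and functors*
$$\min:Q\to\mathrm{Psh}(J),\qquad w_\infty:J\to\mathrm{Psh}(Q),$$
*with the following property. If $|{-}|:\mathrm{Psh}(Q)\to\mathrm{Psh}(J)$ is the colimit-preserving extension of $\min$, then $|w_\infty|$ is equivalent to the Yoneda embedding.*

*Proof.* Let $\mathcal L$ be the category of subpresheaves of representables and monomorphisms. It contains $J$ as a full subcategory. An object of $Q$ is a chain $c=(S_0\to\cdots\to S_j)$ of non-invertible arrows of $\mathcal L$, with $j\le2d+1$. A morphism $c\to c'$ is an isomorphism of $c'$ with a subchain of $c$. Length gives the conservative functor, and we put $\min c=S_0$.

For $S\in\mathcal L$, let $\mathrm{Ch}(S)$ be the category of chains of length at most $d$ equipped with a monomorphism from their last term to $S$. It is equivalent to the poset of such chains of subobjects of $S$, under reverse inclusion. Define
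$$w(S)=\operatorname*{colim}_{c\in\mathrm{Ch}(S)}[c],\qquad B(S)=|w(S)|=\operatorname*{colim}_{c\in\mathrm{Ch}(S)}\min c.$$
There is a natural map $\varepsilon:B(S)\to S$. For $S=y_p$, its fibre over $f:q\to p$ is the nerve of the poset of chains in $[y_q,y_p]$ of length at most $d$. This is the subdivision of $V^d(y_q,y_p)$. So the hypothesis gives a section $s:y_p\to B(y_p)$ of $\varepsilon$, natural in $p$.

We now lift the idempotent $s\varepsilon$ to $w$. Let $\widehat w:\mathrm{Psh}(J)\to\mathrm{Psh}(Q)$ be the colimit-preserving extension of $w|_J$. There is a natural map $\widehat w(S)\to w(S)$ for $S\in\mathcal L$, and $\varepsilon$ extends to a transformation $|\widehat w|\to\mathrm{id}$.

For $c\in\mathrm{Ch}(y_p)$ and $c'\in\mathrm{Ch}(\min c)$, the union $c'\cup c$ has length at most $2d+1$. We therefore have a zigzag, natural in $p$:
$$
\begin{aligned}
w(y_p)\simeq\widehat w(y_p)
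&\xrightarrow{\ \widehat w(s)\ }\operatorname*{colim}_c\widehat w(\min c)
\longrightarrow\operatorname*{colim}_c w(\min c)\simeq\operatorname*{colim}_{(c',c)}[c']\\
&\longleftarrow\operatorname*{colim}_{(c',c)}[c'\cup c]
\longrightarrow\operatorname*{colim}_c[c]=w(y_p).
\end{aligned}
$$
The functor $|{-}|$ inverts the backward arrow, because $\min(c'\cup c)=\min c'$. It sends the part of the zigzag after $\widehat w(s)$ to the colimit of the maps $\varepsilon:|\widehat w(\min c)|\to\min c$. This colimit is the component of $\varepsilon$ at $B(y_p)$. By naturality, the whole zigzag is sent to
$$\varepsilon\circ|\widehat w(s)|\simeq s\circ\varepsilon.$$

Let $w_\infty(p)$ be the colimit of infinitely many copies of the zigzag laid end to end. Then $|w_\infty(p)|$ is the telescope of $s\varepsilon$. This is also the telescope of $\varepsilon s\simeq\mathrm{id}$, which is $y_p$.

For computability, use bar constructions for all colimits and for $\widehat w$, and keep each displayed equivalence as a further step of the zigzag. All the maps except $s$ are then explicit. The map $s$ is represented by a map over $y_{(-)}$ from the finite bar resolution of $y_{(-)}$ to $\mathrm{Ex}^rB(y_{(-)})$ for some $r$, and such a map can be found by search. ◁

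*Proof of Theorem A, (1)⇒(2).* Let $d$ bound $\delta$ on $\mathcal K$, and let $e$ list the sieves $I_0\subseteq I_1\subseteq\cdots$ of some $I\in\mathcal K$. Apply Lemma 3.3 to each $I_n$, obtaining $Q^n$ and $w^n_\infty$.

In a Grothendieck $\infty$-topos, let $D_n$ classify small presheaves on $Q^n$. Define $\nu_n:\mathsf{Diag}_{I_n}\to D_n$ and $\rho_n:D_n\to\mathsf{Diag}_{I_n}$ by
$$(\nu_nX)(c)=\{\min c,X\},\qquad(\rho_nF)(p)=\{w^n_\infty(p),F\}.$$
Then $(\rho_n\nu_nX)(p)\simeq\{|w^n_\infty(p)|,X\}\simeq X(p)$, naturally. Hence the tower of composites
$$D_{n+1}\xrightarrow{\rho_{n+1}}\mathsf{Diag}_{I_{n+1}}\to\mathsf{Diag}_{I_n}\xrightarrow{\nu_n}D_n$$
has the same limit as the tower $(\mathsf{Diag}_{I_n})$, namely $\mathsf{Diag}_I$. For a constant sequence this is the splitting of an idempotent by a sequential limit, as in [Shu16].

This limit is the object of fixed points of the shift map on $\prod_nD_n$. The shift is a weighted limit on $Q=\coprod_nQ^n$, with weight $\Theta(c)=\widehat{w}^{\,n+1}_\infty(\min c)$ for $c\in Q^n$. Lemma 3.2, with $m=2d+1$, gives the required family. ◁

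The implication (2)⇒(3) follows by taking $\sum_{e:\mathbb N}\mathsf T(e)$.

## 4 Finitely Coherent Sections

We now make Idea 1.2 precise. We model $\infty$-categories by quasi-categories, so that each has a $k$-skeleton as a simplicial set. We fix inaccessibles $\kappa_i$, and all sites are $\kappa_0$-small.

**Definition 4.1.** A *$k$-coherent section* consists of:

- presheaf $\infty$-toposes $\mathcal A$ and $\mathcal D$;
- functors $G,H:\mathcal A\to\mathcal D$, whose values at each object of the site of $\mathcal D$ are corepresented by small objects of $\mathcal A$, and a transformation $\pi:H\to G$;
- a small connected object $Y\in\mathcal D$ and a transformation $\sigma:Y\times G\to H$ over $G$;
- a section $v$ of the restriction of $\pi$ to $\mathrm{sk}_k\mathcal A$, together with a homotopy $\sigma\simeq v\circ\mathrm{pr}$ over $G$ on $\mathrm{sk}_k\mathcal A$.

Thus $\sigma$ is a connected family of fully coherent sections, which is constant up to level $k$. For a diagram $Z$ in $\mathcal A$, let $\mathrm{Sec}(Z)\in\mathcal D$ be the object of sections of the map of diagrams $HZ\to GZ$. The family $\sigma$ induces a map $\sigma_Z:Y\to\mathrm{Sec}(Z)$.

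**Theorem 4.2.** *For each $k\ge2$ suppose given a $k$-coherent section, a sketch $\mathbb S_k$, and a small $\mathbb S_k$-algebra $Z_k$ in $\mathcal A_k$. Suppose that $(\mathsf{Ax},\mathsf T)$ captures the class of all $\mathbb S_k$, and that either $\mathsf{Ax}=\mathbf 1$ or each $Y_k$ has a global element. Then for all large $k$, the map $\sigma_{Z_k}$ factors through the terminal object.*

*Proof.* Write a superscript $\infty$ for the reduced product, as in
$$\mathcal A^\infty=\operatorname*{colim}_n\prod_{k\ge n}\mathcal A_k.$$
A simplex of $\mathcal A^\infty$ is the germ of a sequence of simplices. An $m$-simplex lies in the $k$-skeleton once $k\ge m$. So the $v_k$ define a section $v$ of $H^\infty\to G^\infty$ on all of $\mathcal A^\infty$, together with a homotopy $\sigma\simeq v\circ\mathrm{pr}$.

*Step 1: a model built from $v$.* Let $\mathcal B_k=\mathrm{Gl}(H_k)$. Define
$$
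\begin{aligned}
E_v&:\mathcal B^\infty\to\mathcal D^\infty,&(A,X)&\mapsto X\times_{HA}GA,\\
E_\sigma&:\mathcal B_k\to\mathcal D_k/Y_k,&(A,X)&\mapsto X\times_{HA}(Y\times GA),
\end{aligned}
$$
using $v$ and $\sigma$ respectively. Both are left exact and preserve $i$-small maps. Put $\mathcal C=\mathrm{Gl}(E_v)$ and $\mathcal C_k=\mathrm{Gl}(E_\sigma)$.

Gluing presheaf toposes along a pointwise corepresentable functor gives the presheaf topos on the collage of their sites. So each $\mathcal C_k$ is a Grothendieck $\infty$-topos with its standard universes.

The homotopy $\sigma\simeq v\circ\mathrm{pr}$ identifies $Y\times E_v$ with $E_\sigma^\infty$. By Lemma 2.6 we obtain a logical functor $\ell:\mathcal C\to\mathcal C^\infty$ over $\mathcal B^\infty$. It is conservative, because each $Y_k\to1$ is an effective epimorphism. Hence $\mathcal C$ is a model, and so is
$$\mathcal M=\mathcal C\times_{\mathcal C^\infty}\prod_k\mathcal C_k.$$

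*Step 2: an interpretation.* Choose an interpretation in $\mathcal M$ by Lemma 2.7. It induces a standard interpretation in each $\mathcal C_k$.

We claim that $\mathsf{Ax}$ has a global element $a$ in $\mathcal M$. This is clear if $\mathsf{Ax}=\mathbf 1$. Otherwise, pulling back along the global elements of the $Y_k$ gives a left exact retraction of $\ell$. By hypothesis $\mathsf{Ax}$ has a global element in each $\mathcal C_k$, hence in $\mathcal C^\infty$, and hence in $\mathcal C$. The image of this last element under $\ell$ is represented by elements in $\mathcal C_k$ for large $k$. Choosing the remaining finitely many arbitrarily gives $a$.

Write the image of $\mathsf T(a)$ in $\mathcal C$ as
$$\big(T_0,\quad T_1\to HT_0,\quad T_2\to E_v(T_0,T_1)\big).$$
In each $\mathcal C_k$ choose a monomorphism $\mathsf{Alg}_{\mathbb S_k}\to\mathsf T(a)$. Its first component carries the classifying map of $Z_k$ to a point of the first component of $\mathsf T(a)$. These points assemble to $z:1\to T_0$.

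Let $X_1\in\mathcal D^\infty$ be the fibre of $T_1$ over $Hz$. Pulling back $T_2$ along the map $(1,X_1)\to(T_0,T_1)$ gives
$$X_2\to E_v(1,X_1)=X_1.$$
The same construction in the toposes $\mathcal C_k$ gives $Y\times X_2\to Y\times X_1$.

*Step 3: the fibres of the classifier.* We apply this construction to $\mathsf{Alg}_{\mathbb S_k}$ in $\mathcal C_k$, and drop the index $k$. By the universal property of the classifier, a map from $D\in\mathcal D$ to the first fibre is a small algebra $X$ over $D$ with a map
$$X\to D\times HZ.$$
Requiring $X\to D\times GZ$ to be an equivalence cuts out $\mathrm{Sec}(Z)$. Any such $X$ is automatically an algebra, since $G$ preserves limits.

For $D$ over $Y$, a map from $D$ to the second fibre consists of $X$ as above, together with a small algebra $X'$ over $D$ and a map
$$X'\to X\times_{D\times HZ}(D\times GZ),$$
where the pullback uses $\sigma$. Require also that $X\to D\times GZ$ and $X'\to X$ be equivalences. The data then amount to a section $\tau$ and a homotopy $\tau\simeq\sigma$, so they form a contractible space.

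Through the chosen monomorphisms, we conclude that $\mathrm{Sec}(Z)$ is a subobject of $X_1$. Moreover $Y\times X_2$ has a subobject that projects to $Y$ by an equivalence, and whose map to $X_1$ is $\sigma_Z$.

*Step 4: descent.* Since $Y_k$ is connected, every subobject of a product $Y_k\times X$ is pulled back from $X$. So the subobject just found is $Y\times P$ for some $P\subseteq X_2$. From $Y\times P\simeq Y$ we get $P\simeq1$.

Thus $\sigma_Z$ factors as $Y\to P\to X_1$. The map $P\to X_1$ lands in $\mathrm{Sec}(Z)$, because $Y\to P$ is an effective epimorphism. This factorisation holds in $\mathcal D^\infty$, and hence in $\mathcal D_k$ for all large $k$. ◁

## 5 Obstructions to Definability

We now construct $k$-coherent sections that detect $V^k$. Fix a finite shape $J$ and an integer $k\ge2$, and let $M$ bound the number of arrows into any object of $J$. Fix also a finite poset $\mathcal U$ and a functor $Y$ from $\mathcal U$ to $(M+1)$-connected finite simplicial sets. We write $*$ for the join of spaces.

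**Proposition 5.1.** *There is a $k$-coherent section, a small diagram $Z:J^{\mathrm{op}}\to\mathcal A$, and a map*
$$\mathrm{Map}(1,\mathrm{Sec}(Z))\longrightarrow\lim_{\mathrm{Tw}(J)\times\mathcal U}V^k*Y.$$
*If $\mathcal U$ is a point, then the connected object of the section is constant at $Y$, and this map carries $\sigma_Z$ to the inclusion $Y\to V^k*Y$.*

The proof occupies Sections 5.1 to 5.3. We deduce the main theorems in Section 5.4.

### 5.1 Labelled cells

We first replace $J$ by a poset with a group action. Let $\Lambda(p)$ be the set of injections from the set of arrows into $p$ to $\mathbb N$. Since arrows are monic, $\Lambda$ is a presheaf on $J$, whose elements we call *cells*. Distinct faces of a cell have distinct labels, so each $\lambda\in\Lambda(p)$ generates a copy $\langle\lambda\rangle\subseteq\Lambda$ of $y_p$.

Let $L$ be the poset of subpresheaves of $\Lambda$ contained in some $\langle\lambda\rangle$. Each has at most $M$ cells. The group $\Gamma=\mathrm{Sym}(\mathbb N)$ acts on $\Lambda$ and on $L$. Let $\widetilde J\subseteq L$ be the poset of the $\langle\lambda\rangle$.

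**Lemma 5.2.** *Restriction along $\mathrm{Tw}(\widetilde J)\rtimes\Gamma\to\mathrm{Tw}(J)$ preserves the limit of every diagram of simply connected spaces.*

*Proof.* This functor is fibred in groupoids, and its fibre over $q\to p$ is the action groupoid of $\Gamma$ on $\Lambda(p)$. The action is transitive, and its stabilisers are the full symmetric groups of countably infinite sets. These groups are acyclic [HM83].

Let $F$ be the left Kan extension of the terminal diagram. Its value at $f$ is a colimit of these fibres over the contractible category $(\mathrm{Tw}(J)/f)^{\mathrm{op}}$, so it is acyclic. The limit of the restriction of a diagram $X$ is $\mathrm{Map}(F,X)$, the end of the spaces $\mathrm{Map}(F(f),X(f'))$. By Section 2.3 these are the spaces $X(f')$, so the end is $\lim X$. ◁

### 5.2 Acyclic quotients

For $S,T\in L$ and $u\in\mathcal U$, put
$$W_S(T,u)=V^k(S,T)*Y(u),$$
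where $V^k(S,T)$ is empty if $S\not\subseteq T$. These spaces are $(M+1)$-connected. They are contravariant in $S$ and covariant in $(T,u)$. We enlarge them so that restriction in $S$ becomes acyclic. For now we suppress $(T,u)$.

For a set $X$, let $\mathrm{Lab}(S,X)$ be the poset of subpresheaves $S'\subseteq S$ equipped with a function from their cells to $X$, ordered by extension. Put
$$R(S,X)=\lim_{S'\in\mathrm{Lab}(S,X)^{\mathrm{op}}}W_{S'}.$$
The indexing poset has dimension at most $M$, so this space is simply connected. It is contravariant in $S$ and $X$, and $R(S,1)\simeq W_S$. The group $\mathrm{Sym}(X)^S$, with one factor for each cell of $S$, acts on it.

Let $X_n=\mathbb N^n$ for $n\ge1$. We use the projections $X_{n+1}=X_n\times\mathbb N\to X_n$ and the homomorphisms $g\mapsto g\times\mathrm{id}$. Writing $/\!/$ for homotopy orbits, define
$$\mathfrak S=\operatorname*{colim}_n\mathrm{Sym}(X_n),\qquad R_S=\operatorname*{colim}_nR(S,X_n),\qquad K_S=\operatorname*{colim}_nR(S,X_n)/\!/\mathrm{Sym}(X_n)^S.$$
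There is a fibre sequence $R_S\to K_S\to B\mathfrak S^S$, so $\pi_1K_S=\mathfrak S^S$. The maps $X_n\to1$ and the points $(0,\dots,0)\in X_n$ give maps
$$W_S\to R_S\to W_S$$
whose composite is the identity. Everything here is natural in $S,T,u$ and equivariant for $\Gamma$.

The next lemma is an infinite repetition argument in the style of Wagoner [Wag72]. It applies to wreath products like those in the cone construction of [KT76].

**Lemma 5.3.** *Let $F$ be connected, and let $C=F^{\mathbb N}/\!/\mathrm{Sym}(\mathbb N)$ be the space of countably infinite sets with a map to $F$. The map $\varphi:C\to C$ sending $X$ to $X\times\mathbb N$ is zero on reduced homology over any field.*

*Proof.* The space $C$ is connected. Disjoint union is an associative and commutative operation on it, and $\varphi\simeq\varphi\sqcup\varphi$. Let $\iota:C\to C$ be disjoint union with a base point. Then $\iota\iota\simeq\iota$, by connectedness.

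Let $m\ge1$, suppose that $\varphi_*$ vanishes in positive degrees below $m$, and let $x\in H_m(C)$. In the Künneth formula for the diagonal, only the terms $x\otimes1$ and $1\otimes x$ survive $\varphi_*\otimes\varphi_*$. Hence
$$\varphi_*x=2\,\iota_*\varphi_*x.$$
Applying $\iota_*$ gives $\iota_*\varphi_*x=0$, and so $\varphi_*x=0$. ◁

**Lemma 5.4.** *For $S'\subseteq S$, the map $K_S\to K_{S'}$ is acyclic.*

*Proof.* We may assume that $S$ is $S'$ together with one maximal cell $e$. For $x\in X$, consider the elements of $\mathrm{Lab}(S,X)$ in which $e$ is absent or has value $x$. They form a downward closed subposet. These subposets cover $\mathrm{Lab}(S,X)$, and any two meet in $\mathrm{Lab}(S',X)$.

Hence $R(S,X)$ is the $X$-fold fibre power of a map $R'\to R(S',X)$, and the factor $\mathrm{Sym}(X)$ belonging to $e$ permutes the copies. Both $R'$ and $R(S',X)$ are simply connected, so the fibre of this map is connected. Call it $F_n$ when $X=X_n$.

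The fibre of $K_S\to K_{S'}$ is therefore $\operatorname{colim}_nF_n^{X_n}/\!/\mathrm{Sym}(X_n)$. Each transition map factors through the map $\varphi$ of Lemma 5.3. So the fibre has no reduced homology over any field, and it is acyclic. ◁

### 5.3 Supports

Adjoin a terminal object $\infty$ to $L\times\mathcal U$. We regard $K_S$ as a functor on $(L\times\mathcal U)^\triangleright$ by putting $K_S(\infty)=B\mathfrak S^S$. This is the same construction applied to $W=1$, so Lemma 5.4 holds at $\infty$ too. Let
$$\mathcal A=\mathrm{Fun}\big((L\times\mathcal U)^\triangleright\rtimes\Gamma,\ \mathrm{Spaces}\big),\qquad\mathcal D=\mathrm{Fun}\big((L\times\mathcal U)\rtimes\Gamma,\ \mathrm{Spaces}\big).$$
Define
$$G(A)(S,u)=\mathrm{Map}(K_S,A),\qquad H(A)(S,u)=G(A)(S,u)\times_{A(\infty)}A(S,u).$$
The mapping space forgets the $\Gamma$-action on $A$, and $\Gamma$ acts on $G(A)$ by transport. The map to $A(\infty)$ evaluates at the base point of $B\mathfrak S^S$. Let $\pi:H\to G$ be the projection.

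A map $a:K_S\to A$ sends $R_S(S,u)$ to the fibre of $\pi$ over $a$. Composing with $Y(u)\to W_S(S,u)\to R_S(S,u)$ defines $\sigma:Y\times G\to H$. It remains to construct $v$.

By Lemma 5.4, each $K_S\to K_{S_0}$ is an epimorphism of diagrams. A map $a:K_S\to A$ factors through it exactly when, at every object, $a$ kills the factors of $\pi_1K_S=\mathfrak S^S$ belonging to cells outside $S_0$. So there is a least such $S_0$, the *support* of $a$. The support can only shrink under a map $A\to A'$. It is unchanged when $S$ or $u$ increases, and it is equivariant for $\Gamma$.

Let $\mathcal X$ be the total space of the left fibration classified by $G$. Its objects are the tuples $x=(A,S,u,a)$. We obtain a functor
$$\mathcal X\to\mathcal T,\qquad x\mapsto(\operatorname{supp}a\subseteq S,\ u).$$
Here $\mathcal T$ is the ordinary category of triples $(S_0\subseteq S,u)$, whose morphisms apply an element of $\Gamma$, shrink $S_0$, and increase $S$ and $u$.

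The factorisations $K_{\operatorname{supp}a}\to A$ are natural on $\mathcal X$. Indeed, a natural family of such maps is a point in the limit, over twisted arrows $x\to x'$, of the spaces $\mathrm{Map}(K_{\operatorname{supp}a},A')$. Each of these is naturally a union of components of $\mathrm{Map}(K_{S'},A')$. The tautological family $(a')$ lies in these components, since supports shrink.

We therefore have a natural map on $\mathcal X$,
$$V^k(\operatorname{supp}a,S)*Y(u)\longrightarrow R_{\operatorname{supp}a}(S,u)\longrightarrow\pi^{-1}(a),\tag{5.5}$$
whose restriction to $Y(u)$ is $\sigma$.

Let $\mathcal T_k\subseteq N\mathcal T$ consist of the chains along which $S_0$ shrinks strictly at most $k$ times. The terms $S_0$ of such a chain, transported to its last object, form a simplex of $V^k$ at that object. Here we order the intervals by reverse inclusion, which does not change their homotopy types. These simplices are compatible with faces and degeneracies. They thus define a section over $\mathcal T_k$ of the relative nerve of $V^k$, and so of the left fibration classified by $V^k$ [Lur09, §3.2.5].

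A simplex of $\mathcal X$ lying over $\mathrm{sk}_k\mathcal A$ has at most $k$ spine edges that are nondegenerate in $\mathcal A$. Only these can shrink the support, so the simplex maps into $\mathcal T_k$. Composing our section of $V^k$ with (5.5) gives a section $v$ of $\pi$ on $\mathrm{sk}_k\mathcal A$. The segments of the join give the homotopy $\sigma\simeq v\circ\mathrm{pr}$. This completes the $k$-coherent section.

*Proof of Proposition 5.1.* Define $Z:J^{\mathrm{op}}\to\mathcal A$ by
$$Z(q)=\coprod_{\lambda\in\Lambda(q)}K_{\langle\lambda\rangle}.$$
A cell $\lambda\in T(q)$ determines the point $K_T\to K_{\langle\lambda\rangle}\subseteq Z(q)$ of $G(Z(q))(T,u)$. This is natural in $q,T,u$ and equivariant. The fibre of $\pi$ over this point is $R_{\langle\lambda\rangle}(T,u)$.

A section of $HZ\to GZ$ therefore gives a coherent family of points of these fibres. Retract to $W_{\langle\lambda\rangle}(T,u)$, and restrict to those $T$ generated by a single cell. We obtain a section of $V^k*Y$ over $(\mathrm{Tw}(\widetilde J)\rtimes\Gamma)\times\mathcal U$, which descends by Lemma 5.2. The last assertion holds because $W\to R\to W$ is the identity. ◁

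### 5.4 Proofs of the main theorems

If $J$ is a sieve in a shape $I$, we extend $Z$ to $I$ by empty objects. Sections for the extended diagram restrict to sections for $Z$.

*Proof of Theorem A, (3)⇒(1).* Suppose $\delta$ is unbounded. For each $k\ge2$, choose $I_k\in\mathcal K$ and a finite sieve $J\subseteq I_k$ such that $V^k$ has no section over $\mathrm{Tw}(J)$.

Put $c=M+3$. For $i=1,\dots,c$ in turn, choose $r_i$ greater than the dimension of the nerve of $\mathrm{Tw}(J)\times\mathcal U_1\times\cdots\times\mathcal U_{i-1}$, and let $\mathcal U_i$ be the poset of nonempty subsets of an $r_i$-element set. Take
$$\mathcal U=\mathcal U_1\times\cdots\times\mathcal U_c,\qquad Y(u_1,\dots,u_c)=u_1*\cdots*u_c.$$
These spaces are $(M+1)$-connected. If (3) holds, then Theorem 4.2 and Proposition 5.1 give, for large $k$, a section of $V^k*u_1*\cdots*u_c$ over $\mathrm{Tw}(J)\times\mathcal U$.

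We remove the join factors from the right. For a simply connected space $X$, the $r$-cube $u\mapsto X*u$ is strongly cocartesian, and its initial edges $X\to1$ are $2$-connected. Goodwillie's theorem [Goo92, Theorem 2.3] says that a strongly cocartesian $r$-cube with $k_i$-connected initial edges is $(1-r+\sum k_i)$-cartesian. So
$$X\to\lim_{u\neq\emptyset}X*u$$
has $r$-connected fibres.

Apply this to $X=V^k*u_1*\cdots*u_{i-1}$, which is simply connected since $k\ge2$. By the choice of $r_i$, a section of $X*u_i$ lifts to a section of $X$. After $c$ steps we have a section of $V^k$ over $\mathrm{Tw}(J)$, a contradiction. ◁

*Proof of Theorem B.* First consider an essential class. For each $k\ge2$, choose a finite sieve $J$ in one of its members, containing a closed set $P$ with $H_m(P)\ne0$ for some $m>k$. Apply Proposition 5.1 with $\mathcal U$ a point and $Y=S^{M+2}$. Since $Y$ has a global element, by Theorem 4.2 it suffices to show that $\sigma_Z$ does not factor through the terminal object.

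Suppose it does. Then the inclusion of diagrams $Y\to V^k*Y$ over $\mathrm{Tw}(P)$ factors through the terminal diagram. Put $B=|\mathrm{Tw}(P)|$ and $E=\operatorname{colim}_{\mathrm{Tw}(P)}V^k$. Taking colimits, the map
$$B\times Y\longrightarrow E\sqcup_{E\times Y}(B\times Y)$$
factors through $B$. It therefore kills $\alpha\times[Y]$ for every $\alpha\in H_m(B)$. By Mayer–Vietoris this class comes from $E\times Y$, so $\alpha$ comes from $H_m(E)$. This contradicts Lemma 2.3.

For the two remaining structures, let $J$ be the semi-simplex category truncated at dimension $k+2$, and present $Z$ by a strict diagram of simplicial presheaves. Form a category object by adding to $J$ an object $\star$ with $\mathrm{Hom}(q,\star)=Z(q)$. Its only invertible arrows are identities, so its nerve is a complete Segal object. Adjoin a unit and a zero to its object of arrows, and let non-composable arrows have product zero. This gives a monoid, whose bar construction is an $A_\infty$-space.

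Let $Z'$ be either simplicial object. For each chain $q_0\to\cdots\to q_j$ of non-identity arrows in $J$, the object $Z(q_j)$ is a summand of $Z'_{j+1}$, compatibly with faces. By its definition, $\pi$ is cartesian on inclusions of summands, so sections restrict to them.

The last-vertex functor from the category of these chains to $J$ is a localisation. Restriction of diagrams along it is therefore fully faithful. We obtain a map $\mathrm{Sec}(Z')\to\mathrm{Sec}(Z)$ carrying $\sigma_{Z'}$ to $\sigma_Z$. Hence $\sigma_{Z'}$ does not factor through the terminal object either, and Theorem 4.2 applies. ◁

## 6 Conclusion and Future Work

We have shown that coherence dimension decides which diagrams of cells HoTT can define, with correctness measured in all Grothendieck $\infty$-toposes. For semi-simplicial types, $A_\infty$-spaces and $(\infty,1)$-categories, the obstruction survives every finite list of postulates compatible with that semantics. A theory that defines them must give up some of these models, as in [Abe26], or go beyond finitely many postulates, as in [KS23]. Several questions remain.

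**Internal correctness.** The definitions of Section 3 are proved correct semantically. We have not shown that HoTT proves them equivalent to the usual telescopes for each finite shape.

**The exact power of postulates.** A proposition valid in all $\infty$-toposes does not affect Theorem A, since $\mathsf T$ can be replaced by $\sum_{a:\mathsf{Ax}}\mathsf T(a)$. For general postulates our obstruction is stable, while $\delta$ is unstable. We do not know whether some shape of infinite coherence dimension can be specified by postulates.

**Non-monic shapes.** Both halves of Theorem A use the lattices of subobjects of cells. Direct categories with non-monic arrows may require a different invariant.

## A Verifications for Models

### A.1 Gluing

*Proof of Lemma 2.6.* Finite limits in $\mathrm{Gl}(H)$ are computed componentwise. Let $(f,g):(A,X)\to(B,X')$ be a map, and let $(C,Z)$ lie over $(A,X)$. Put $C'=\Pi_fC$. The counit $A\times_BC'\to C$ induces
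$$X\times_{HB}HC'\to X\times_{HA}HC.$$
Pull back $Z$ along this map, and let $Z'$ be the dependent product of the result along $X\times_{HB}HC'\to X'\times_{HB}HC'$.

A map $(D,X'')\to(C',Z')$ over $(B,X')$ then amounts to a map $A\times_BD\to C$ over $A$, together with a map $X\times_{X'}X''\to Z$ over $X\times_{HA}HC$. Thus $(C',Z')$ is the dependent product.

Let $U'_i\to HU_i$ be the object of fibrewise maps from $H\widetilde U_i$ to the universe $U_i$ of $\mathcal D$. A map $(B,X')\to(U_i,U'_i)$ amounts to an $i$-small map $A\to B$ and an $i$-small map $X\to X'\times_{HB}HA$. So $(U_i,U'_i)$ is the base of a univalent map.

The map $HA\to HB$ is $i$-small. Moreover $i$-small maps are closed under composition and, using diagonals, under left cancellation. Hence the classified maps are exactly those with $i$-small components.

The closure and size conditions follow from these formulas. The formulas are preserved by the projection to $\mathcal A$ and by logical functors on $\mathcal D$. ◁

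### A.2 Strict interpretations

*Proof of Lemma 2.7.* We use the presheaf method of [Che22, Mar26, Pet26], and add the inductive types. Regard the model $\mathcal E$ as small in a larger set-theoretic universe. Present $\mathrm{Psh}(\mathcal E)$ by an injective model structure on simplicial presheaves. It is right proper and its cofibrations are the monomorphisms.

By [Shu19], for every large enough inaccessible $\lambda$ there is a univalent fibration with fibrant base $\mathcal V^\lambda$, of which every $\lambda$-small fibration is a strict pullback. Choose such cardinals $\lambda_0<\lambda_1<\cdots$. Factor the classifying map of the Yoneda image of $\mathsf{el}_i$ as an equivalence followed by a fibration $\mathcal V_i\to\mathcal V^{\lambda_i}$.

A type of level $i$ in context $\Xi$ will be a map $\Xi\to\mathcal V_i$. By homotopy lifting, every $\lambda_i$-small fibration that is a homotopy pullback of $\mathsf{el}_i$ is strictly classified by $\mathcal V_i$.

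The Yoneda embedding preserves finite limits and dependent products. Hence the strict unit, $\Sigma$, $\Pi$ and path fibrations are classified at the expected levels, and $\mathcal V_i$ is a univalent universe of level $i+1$. As in [KL21, §1.4], we choose each operation once in its generic context, which makes it strictly stable under substitution. All these generic contexts are equivalent to representables.

Now consider an inductive type former, with generic context of parameters $\Xi$. Since $\mathcal E$ is a model, there is a homotopy-initial algebra $N_0$ over $\Xi$. It satisfies induction with computation rules holding up to paths [AGS17, Soj15].

Let $N$ be initial among the strict algebras for the point constructors that are equipped with

- a strict homomorphism to $N_0$, and
- an operation extending partial elements in the fibres of that homomorphism.

This is a $W$-type with reductions [Swa18]. It is built from polynomial functors and colimits by the usual transfinite iteration. So it is $\lambda_i$-small over $\Xi$, and it remains initial after pullback along any map to $\Xi$.

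The extension operation makes $N\to N_0$ a trivial fibration. Thus $N$ is a type of the right level, any path constructor lifts to it, and it is again homotopy-initial.

Given a motive $P$ over $N$ with methods, induction gives a section $t$ with computation paths. These paths make the family
$$x\mapsto\sum_{p:P(x)}(p=t(x))$$
a strict algebra over $N$ for the point constructors. This family is a trivial fibration, so it has an extension operation lying over that of $N$. Initiality gives a section that commutes strictly with the point constructors. Its first component is the required eliminator. Its second component transports the computation rule for the path constructor from $t$.

We have constructed a strict model of HoTT. Its interpretation functor preserves display maps and their pullbacks, path objects, dependent products and universes, and it sends contexts to representables up to equivalence. It therefore induces a logical functor $\mathsf{Syn}\to\mathcal E$. ◁
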